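# Existence and uniqueness of ancient ovals with a quotient neck in the 4-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we construct a compact, $\kappa$-noncollapsed, Type II ancient Ricci flow on an $S^2$-bundle over $S^2$. Its neck is modelled on $\mathbb R\times S^3/\mathbb Z_k$ and its tips on Appleton's steady soliton. We prove that, up to scaling and time translation, it is the only $U(2)$- and reflection-symmetric solution with these backward limits.

**Contents.** 1. Introduction. 2. Outline of the proof of Theorem 1.4. 3. The cylindrical region. 4. The tip region. 5. Proof of Theorem 1.4. Appendix A. A priori bounds for ovals.

## 1. Introduction

Let $g(t)$, $-\infty<t<T$, be an ancient solution of the Ricci flow
$$\partial_tg=-2\operatorname{Ric}\tag{1.1}$$
on a closed four-manifold. We study solutions which, at very negative times, consist of a long neck and two caps.

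Such solutions are well understood when the cross-section of the neck is a round sphere. Perelman [Pe] constructed one on $S^3$, with caps modelled on the Bryant soliton, and its asymptotics were found in [ABDS]. Daskalopoulos and Sesum [DS] proved its uniqueness under rotation and reflection symmetry, building on the mean curvature flow argument of [ADS]. The symmetry assumptions were removed in [BDS], and the noncompact case is due to Brendle [Br2]. For higher dimensions see [BN], [BDNS], [He], and for the cylinders $\mathbb R^j\times S^{n-j}$ see [BL], [DDSZ]. We will use the following result.

**Theorem 1.1** ([BDNS, Theorem 1.3]). *Consider rotationally symmetric ancient solutions on $S^4$ which are not round, have bounded curvature, and are $\kappa$-noncollapsed, uniformly PIC and weakly PIC2. Any two of them agree up to diffeomorphism, time translation and parabolic rescaling.*

This solution is the four-dimensional Perelman oval. It is also reflection symmetric.

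In dimension four there are also *quotient necks* $\mathbb R\times S^3/\Gamma$. Haslhofer's conjectural classification [Ha] leaves them out, and he predicts new phenomena for them. The reason is a family of noncollapsed steady solitons found by Appleton [Ap] on the line bundles $\mathcal O(-k)\to\mathbb{CP}^1$, $k\ge3$. They are asymptotic to the Bryant soliton modulo $\mathbb Z_k$. Their uniqueness among $U(2)$-invariant noncollapsed steady solitons was proved by Deng and Wang [DW], by Law [La] and, as reported in [DW], by Ribeiro and Tran. Law also studies their stability.

The compact side of this picture has been missing. The quotient of Perelman's oval by $\mathbb Z_k$ has two orbifold points, and to our knowledge no smooth compact solution with this neck was known.

**Question 1.2.** *Does Perelman's oval have a smooth analogue for the neck $\mathbb R\times S^3/\mathbb Z_k$? If so, is it unique?*

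Fix $k\ge3$ and let $\Sigma=S^3/\mathbb Z_k$, where $\mathbb Z_k$ acts on $\mathbb C^2$ by scalars. Write the unit metric on $\Sigma$ as $\omega^2+g_{FS}$, with $\omega$ dual to the Hopf fibres. Let $M_k$ be the double of the closed disc bundle of $\mathcal O(-k)$. It is $S^2\times S^2$ for even $k$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ for odd $k$.

Both $M_k$ and $S^4/\mathbb Z_k$ arise from $[-1,1]\times\Sigma$ by collapsing the two ends, which we call the *tips*. A metric on either space is *symmetric* if it has the form
$$g=ds^2+a^2\omega^2+b^2g_{FS},\tag{1.2}$$
where $s$ is the signed distance from the equator and $a,b$ are even functions of $s$. Equivalently, it is invariant under $U(2)$, complex conjugation and reflection. We denote by $\mathfrak A$ Appleton's soliton and by $\mathfrak B$ the Bryant soliton modulo $\mathbb Z_k$, each scaled so that $R=1$ at its tip.

**Definition 1.3.** A symmetric ancient solution on $M_k$ (respectively $S^4/\mathbb Z_k$) is an *oval of type $\mathfrak A$* (respectively *type $\mathfrak B$*) if the following hold. Convergence is pointed, smooth and equivariant.

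- **(O1)** For $t\ll0$ the scalar curvature at the tips is a positive number $\lambda(t)^{-2}$, and $\lambda^{-2}g(t)$, based at a tip, converges to $\mathfrak A$ (respectively $\mathfrak B$) as $t\to-\infty$.
- **(O2)** If $t_j\to-\infty$ and $\operatorname{dist}(x_j,\text{tips})/\lambda(t_j)\to\infty$, then $b(x_j,t_j)^{-2}g(t_j)$, based at $x_j$, converges to $\mathbb R\times\Sigma$.

These conditions involve no rates and no curvature sign. The quotient of Perelman's oval is of type $\mathfrak B$ [BDNS, Section 2]. Our main result answers Question 1.2.

**Theorem 1.4.** *For every $k\ge3$ there exists an oval of type $\mathfrak A$ on $M_k$. It is unique up to diffeomorphism, time translation and parabolic rescaling.*

An important step is to determine the asymptotics. Set
$$\psi=(ab^2)^{1/3},\qquad u=\frac{\psi}{\sqrt{|t|}},\qquad\sigma=\frac s{\sqrt{|t|}},\qquad\tau=-\log|t|.$$

**Theorem 1.5.** *Every oval of either type satisfies, as $t\to-\infty$:*

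1. *$u^2=4-\dfrac{\sigma^2-2}{|\tau|}+o(|\tau|^{-1})$, uniformly for bounded $\sigma$;*
2. *$u^2=4-\sigma^2/|\tau|+o(1)$, uniformly on the whole space;*
3. *$\lambda^2=(1+o(1))\,|t|/\log|t|$, and the diameter is $(4+o(1))\sqrt{|t|\log|t|}$.*

By (O1) and (O2), the curvature at every point is comparable to $(\psi+\lambda)^{-2}$ and the geometry is bounded at that scale. So ovals are $\kappa$-noncollapsed, and by Theorem 1.5 they are of Type II. Hence $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ each carry infinitely many distinct ancient ovals. These have sectional curvatures of both signs, because $\mathfrak A$ does.

We do not prove that (O1) and (O2) follow from the blow-down being a cylinder, and we do not treat solutions without symmetry.

The proof adapts the main idea of [DS]. The difference of two solutions is estimated separately in a cylindrical region and a tip region. At the tip, a weighted Poincaré and energy inequality forces it to decay. At the cylinder, an invariance of the flow removes the growing mode. Here we apply this scheme to flows on *different* spaces, and obtain a correspondence between the two types of ovals.

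Section 2 sets up the proof. Sections 3 and 4 treat the two regions, and Section 5 proves Theorem 1.4. The appendix proves Theorem 1.5.

## 2. Outline of the proof of Theorem 1.4

### 2.1. Equations under the symmetry

Put
$$Q=\frac ab,\quad q=\log Q,\quad Z=\psi_s^2,\quad p=\psi\psi_{ss},\quad m=p+Z=\tfrac12(\psi^2)_{ss},\quad E=q^2+\psi^2q_s^2.$$
Time derivatives are taken at a fixed point of the manifold unless we say otherwise. On invariant functions $\Delta=\partial_s^2+3\psi^{-1}\psi_s\partial_s$, and (1.1) becomes
$$(\partial_t-\Delta)\log\psi=-\frac{2w}{\psi^2},\qquad(\partial_t-\Delta)q=\frac{4(1-Q^2)}{b^2},\qquad\partial_t\,ds=\Big(\frac{3p}{\psi^2}+\frac23q_s^2\Big)ds,\tag{2.1}$$
where $w=\frac13(4Q^{2/3}-Q^{8/3})=1+O(q^2)$. In particular,
$$(\psi^2)_t=2p+4Z-4w,\qquad(\partial_t-\Delta)\psi^2=-4w-4Z.\tag{2.2}$$
By (O1), $(\lambda^2)'\to0$, because $\partial_tR$ vanishes at the tip of a steady soliton.

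Let $\tilde g(t)$ be symmetric metrics with error $\mathcal E=\partial_t\tilde g+2\operatorname{Ric}(\tilde g)$. Then $\tilde g+h$ solves the Ricci–DeTurck flow with background $\tilde g$ exactly when
$$\partial_th=\Delta_Lh+N(h)-\mathcal E,\qquad|N(h)|\le C\big(|h||\nabla^2h|+|\nabla h|^2+|\mathrm{Rm}||h|^2\big).\tag{2.3}$$
Here $\Delta_L$ is the Lichnerowicz Laplacian, $|h|$ is small, and all norms refer to $\tilde g$. The equation preserves symmetry. The DeTurck vector field is radial, so all diffeomorphisms below act only on the interval $[-1,1]$.

### 2.2. The two regions and the weight

Define
$$\zeta=4+|\tau|(4-u^2),\qquad\varrho=\sqrt{|t|/\zeta},\qquad\Phi=e^{\frac34\tau+\frac3{16}\zeta}=\exp\Big(\frac34-\frac3{16}\,\frac{|\tau|\psi^2}{|t|}\Big).$$
For a tensor $T$ we write $T=o(\Phi)$ if $\sup\varrho^j|\nabla^jT|/\Phi\to0$ as $t\to-\infty$, for every $j$.

For large $L$, the *tip region* is $\{\psi^2\le L\lambda^2\}$. Its complement, the *cylindrical region*, has the central part $\{\zeta\le L\}$. The appendix proves the following bounds together with Theorem 1.5.

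**Proposition 2.1.** *For every oval there is $\Lambda_0$ such that the following holds for $t\ll0$ on the set $\mathcal N$ of points at distance at least $\Lambda_0\lambda$ from the tips. We have $m<0$, $\zeta\ge1$, and*
$$|m|+E\le C\big(|\tau|^{-1}+Z^2\big),\qquad(1-Z)\,\psi^2Z\le(1+o(1))\frac{|t|\,\zeta}{\tau^2}.$$
*Moreover $|\tau|m\to-1$ and $|\tau|(Z+E)\to0$, uniformly for bounded $\sigma$.*

### 2.3. The conclusion

The solitons $\mathfrak A$ and $\mathfrak B$ agree exponentially well at infinity. We can therefore exchange the caps of an oval at the cost of a small error. In Section 5 we correct this error by a tensor $h=o(\Phi)$.

The weight $\Phi$ is a supersolution between the centre and the tip. At the tip it is square integrable against the soliton measure, so an energy estimate applies. At the centre it behaves like $e^{3\tau/4}$, and the only mode growing faster is time translation.

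Exchanging the caps of Perelman's oval gives existence. Exchanging the caps of any oval of type $\mathfrak A$ gives Perelman's oval, by Theorem 1.1. So two ovals of type $\mathfrak A$ differ by $o(\Phi)$ after normalization, and the same estimate shows that they coincide.

## 3. The cylindrical region

**Lemma 3.1.** *For an oval, large $L$ and $t\ll0$, the following hold.*

*(a) $\varrho\le C(\psi+\lambda)$, so $\varrho^{2+j}|\nabla^j\mathrm{Rm}|\le C_j$. On parabolic balls of radius $c\varrho$, the functions $\Phi$ and $\varrho$ vary by bounded factors.*

*(b) On $\{\zeta\ge L,\ \psi^2\ge L\lambda^2\}$ we have $\varrho^2|\mathrm{Rm}|\le C/L$ and*
$$(\partial_t-\Delta)\Phi\ge\frac{\Phi}{40\varrho^2}.$$

*(c) For bounded $\sigma$, we have $\zeta\to\sigma^2+2$ and $|t|\partial_t\zeta\to\sigma^2$. In the tip region, $\log\Phi=\frac34-\frac3{16}\psi^2/\lambda^2+o(1)$.*

*Proof.* If $u^2\ge2$, then $\varrho^2\le\psi^2/\zeta$. If $u^2\le2$, then $\zeta\ge2|\tau|$ and $\varrho\le\lambda$. This gives the curvature bounds in (a) and (b).

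By (2.2),
$$|t|\,\partial_t\zeta=u^2-4-|\tau|\big(u^2-4w+4Z+2p\big),\qquad|\nabla\zeta|^2=\frac{4\tau^2\psi^2Z}{t^2}.$$
On $\mathcal N$ we have $u^2\ge c/|\tau|$, so Proposition 2.1 gives $|\tau|Z\le C\zeta$. Hence $|\partial_t\zeta|+|\nabla\zeta|^2\le C\varrho^{-2}$ on $\mathcal N$. Outside $\mathcal N$, the function $\zeta-4|\tau|$ is bounded. This proves (a). Part (c) follows from the same formula, Proposition 2.1 and Theorem 1.5.

For (b), (2.2) gives
$$\frac{|t|(\partial_t-\Delta)\Phi}{\Phi}=\frac3{16}\Big[|\tau|(4w+4Z)-(|\tau|-1)u^2-\frac34\,\frac{\tau^2\psi^2Z}{|t|}\Big].$$
For large $L$, the slope $Z$ is small on the set in question. Proposition 2.1 then gives $|\tau|(4w+4Z)\ge4|\tau|-C$ and $\tau^2\psi^2Z/|t|\le1.05\,\zeta$. So the right side is at least $\zeta/30-C\ge\zeta/40$. ∎

An invariant symmetric 2-tensor is diagonal. We write $h_0,h_1,h_2$ for its eigenvalues in the radial, Hopf and horizontal directions.

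**Lemma 3.2.** *Let $h$ be an invariant solution of $\partial_th=\Delta_Lh$ on the shrinking cylinder $ds^2+4|t|(\omega^2+g_{FS})$, with*
$$|h|\le C|t|^{-3/4}e^{3s^2/(16|t|)}.$$
*Suppose that $h$ is defined for all $t\le-1$, or that it is defined on $[t_0,-1]$ and is a constant multiple of $\operatorname{Ric}$ at $t_0$. Then $h$ is a constant multiple of $\operatorname{Ric}$.*

*Proof.* The functions $h_0$, $|t|^{-2}(h_1-h_2)$ and $|t|(h_1+2h_2)$ solve the heat equation on $\mathbb R$. They lie in its uniqueness class, which settles the second case.

In the first case, represent them by the heat kernel from a time $t'\to-\infty$. Since $\frac3{16}<\frac14$, at a fixed point the first two are $O(|t'|^{-3/4})$, and the $s$-derivative of the third is $O(|t'|^{1/4-1/2})$. So the first two vanish and the third is constant. ∎

## 4. The tip region

In this section $r$ is the distance from the tip of $\mathfrak A$ or $\mathfrak B$, and primes denote $d/dr$. The potential satisfies $\operatorname{Ric}+\nabla^2f=0$ and $R+f'^2=1$. Set
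$$\alpha=\log a,\quad\beta=\log b,\quad y=(\alpha,\sqrt2\beta),\quad\mu=\alpha+2\beta-f,\quad\xi=\mu',$$
and $W=1+8e^{-2\beta}-2e^{2\alpha-4\beta}$, viewed as a function of $y\in\mathbb R^2$. The soliton equations are
$$y''+\xi y'=-\tfrac12\nabla W,\qquad\xi'=-|y'|^2,\qquad\xi^2-|y'|^2=W.\tag{4.1}$$
The first of them says
$$(e^\mu\alpha')'=\frac{2Q^2e^\mu}{b^2},\qquad(e^\mu\beta')'=\frac{(4-2Q^2)e^\mu}{b^2}.$$
Up to a constant, $e^\mu dr$ is the measure $e^{-f}dV$.

We use these facts from [Ap, Theorems 1.2, 2.1, 6.1 and Lemma 4.2]. For each $\vartheta>0$ there is a local solution with $a(0)=0$, $a'(0)=k$, $b(0)=\vartheta$ and $f''(0)=-\frac12$. It depends smoothly on $\vartheta$, with $a$ odd and $b,f$ even in $r$. For some $\vartheta$ it is complete, with $f'<0$ for $r>0$, $Q\le1$ and $Q\to1$. This solution is $\mathfrak A$. Uniqueness for the ODE satisfied by $q$ gives $Q<1$.

### 4.1. The ends of the solitons

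**Lemma 4.1.** *On both solitons $\xi\ge1$. As $r\to\infty$,*
$$b^2/r\to4,\qquad f'\to-1,\qquad b^2Z\to4,\qquad m/Z^2\to-\tfrac12.$$
*In the coordinate $b$, the two metrics and the two vector fields $\nabla f$ differ by $O(e^{-b^2/5})$, with all derivatives. On $\mathfrak A$ we have $q'>0$, and for $r\ge1$,*
$$q'\ge c\,r^{-3}e^{-\mu},\qquad|q''|\le Cq'.\tag{4.2}$$

*Proof.* By (4.1), $\alpha'$ and $\beta'$ are positive, and $\xi$ is decreasing with $\xi>1$. On $[1,\infty)$ the function $|y'|^2$ is integrable and $y''$ is bounded, so $y'\to0$. The equation for $\beta$ then forces $b\to\infty$. Hence $\xi\to1$ and $f'\to-1$.

The function $v=bb'$ satisfies
$$v'=4-2Q^2-(\xi-2\beta')v.\tag{4.3}$$
So $v\to2$ and $b^2/r\to4$.

On $\mathfrak A$ we have $(e^\mu q')'=-4(1-Q^2)e^\mu/b^2<0$. Since $Q<1$ and $Q\to1$, this forces $q'>0$. Thus $q'\le Ce^{-\mu}\le Ce^{-r}$, and $q$ and its higher derivatives obey the same bound. Since $\xi\ge1$,
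$$1-Q^2\le2|q|\le2e^\mu q'\int_r^\infty e^{-\mu}\le2q'.$$
Hence $0\ge(\log(e^\mu q'))'\ge-8/b^2$, which gives (4.2).

With $x=b^2$, equation (4.3) reads on both solitons
$$2v\,v_x=2-v\sqrt{1+6/x+3v^2/x^2}+2v^2/x+O(e^{-r}).$$
Its linearization has coefficient tending to $-\frac14$. So the two functions $v$ differ by $O(e^{-\gamma x})$ for every $\gamma<\frac14$, and so do their derivatives. The metric and $f'$ are determined algebraically by $v$, $Q$ and $q'$, which proves the comparison.

The same equation and its derivative give $v=2+2/x+O(x^{-2})$ and $v_x=-2/x^2+O(x^{-3})$. Up to exponentially small terms, $Z=v^2/x$ and $m=2vv_x$. The remaining limits follow. ∎

### 4.2. A positive Jacobi field

On $\mathfrak A$ we use $Q$ as the independent variable, as is also done in [DW]. A dot denotes $\partial_\vartheta$ at fixed $Q$, evaluated at $\mathfrak A$. Put
$$A_1=(bQ')^{-2},\qquad A_2=\frac{\beta'}{Q'},\qquad A_3=\frac{2\beta'-f'}{Q'},\qquad G=4Q(1-Q^2).$$

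**Lemma 4.2.** *We have $\dot\beta>0$ everywhere, and $\dot A_1/A_1\ge ce^{-f}$ for large $r$.*

*Proof.* From (4.1) we get $\xi/Q'=A_3+A_2+1/Q$ and $Q''/Q'^2=-A_3-A_2-GA_1$. Therefore
$$\begin{aligned}
\partial_QA_1&=2A_1(A_3+GA_1),\\
\partial_QA_2&=-A_2/Q+(4-2Q^2+GA_2)A_1,\\
\partial_QA_3&=A_3/Q+A_3^2+2A_2A_3-2A_2^2+(GA_3-2Q^2)A_1.
\end{aligned}\tag{4.4}$$

We claim that $GA_3>2Q^2$ on $\mathfrak A$. This says that $e=Q/A_3-2(1-Q^2)$ is negative. Where $e\ge0$, the third equation gives $\partial_QA_3\le A_3/Q+\frac32A_3^2$, and so $\partial_Qe\ge\frac52Q$. If $e\ge0$ at some $Q>0$, then $e$ has a positive lower bound as $Q\to1$. This is impossible, because $A_3\to\infty$.

Also $A_3>2A_2$, because $f'<0$. So all off-diagonal coefficients in the linearization of (4.4) are nonnegative.

At $Q=0$ we have $A_1=k^{-2}$ and $A_2=0$ for every $\vartheta$, while
$$A_3=k^{-2}(4+\vartheta^2/2)\,Q+O(Q^3).$$
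Thus $\dot A_3>0$ for small $Q>0$. The first two equations then give $\dot A_1>0$ and $\dot A_2>0$ there. By the sign of the coefficients, all three remain positive. Hence
$$\dot\beta=\frac1\vartheta+\int_0^Q\dot A_2\,dQ>0.$$

Comparing the third equation with its linearization gives $\partial_Q\log(\dot A_3/A_3)\ge A_3$. Since $A_3Q'\ge-f'$, we get $\dot A_3/A_3\ge ce^{-f}$ for $r\ge1$. The first equation now yields $(\dot A_1/A_1)'\ge2\dot A_3Q'\ge2c\,(e^{-f})'$. ∎

### 4.3. The Poincaré inequality and the energy estimate

Let $\|\cdot\|$ be the norm of $L^2(e^\mu dr)$. Since $\xi\ge1$, every compactly supported $\varphi$ satisfies
$$\|\varphi\|^2\le\int\varphi^2(e^\mu)'\,dr\le2\|\varphi\|\|\varphi'\|.$$
For invariant tensors this gives the Poincaré inequality
$$\|\nabla h\|^2\ge\tfrac14\|h\|^2.\tag{4.5}$$
Set $\mathcal Lh=\Delta h-\nabla_{\nabla f}h+2\mathrm{Rm}(h)$ and
$$\mathcal Q(h)=\int\big(|\nabla h|^2-2\mathrm{Rm}(h,h)\big)e^\mu dr.$$

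**Proposition 4.3.** *On both solitons there is $c>0$ such that $\mathcal Q(h)\ge c\|h\|^2$ for all invariant $h$ with $\|h\|+\|\nabla h\|<\infty$.*

We claim no novelty for the stability of these solitons as such; compare [Br1] and [La]. We prove the form that we need. The function $\Xi$ below is a local superpotential in the sense of [BDW].

*Proof.* The integrand of $\mathcal Q$ is
$$\begin{aligned}&h_0'^2+h_1'^2+2h_2'^2+2\alpha'^2(h_0-h_1)^2+4\beta'^2(h_0-h_2)^2+\frac{4Q^2}{b^2}(h_1-h_2)^2\\&\quad-4K_{01}h_0h_1-8K_{02}h_0h_2-8K_{12}h_1h_2-4K_{23}h_2^2,\end{aligned}\tag{4.6}$$
where
$$K_{01}=-\frac{a''}a,\quad K_{02}=-\frac{b''}b,\quad K_{12}=\frac{Q^2}{b^2}-\alpha'\beta',\quad K_{23}=\frac{4-3Q^2}{b^2}-\beta'^2.$$

We will write $\mathcal Q$ as an integral of squares, and show that these squares cannot all vanish for a nonzero $h$ of finite energy. This suffices. Indeed, suppose that $h^{(i)}$ are compactly supported, with $\|h^{(i)}\|=1$ and $\mathcal Q(h^{(i)})\to0$. By (4.5), the curvature term in $\mathcal Q(h^{(i)})$ stays away from zero. Since $|\mathrm{Rm}|\to0$ at infinity, a weak limit is nonzero. The squares vanish for this limit, a contradiction.

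*Step 1: the soliton $\mathfrak B$.* All $K_{ij}$ are positive, so all cross terms in (4.6) have negative coefficients. The eigenvalues $R_i$ of $\operatorname{Ric}$ are positive, and $\mathcal L\operatorname{Ric}=0$. Substituting $h_i=R_i\varphi_i$ and integrating by parts turns the integrand into a combination of $\varphi_i'^2$ and $(\varphi_i-\varphi_j)^2$ with positive coefficients. These vanish only for multiples of $\operatorname{Ric}$, and $\|\operatorname{Ric}\|=\infty$.

*Step 2: the squares on $\mathfrak A$.* With $H=(h_1,\sqrt2h_2)$, expression (4.6) equals
$$h_0'^2+|H'|^2+2|y'|^2h_0^2+4h_0\langle y'',H\rangle+2\langle y',H\rangle^2-\tfrac12\nabla^2W(H,H).\tag{4.7}$$
Since $\dot\beta>0$, the map $(r,\vartheta)\mapsto y$ is a local diffeomorphism along $\mathfrak A$. So $\xi$ defines a function $\Xi(y)$ near this curve.

Let $I=\partial_\vartheta\xi+\langle y',\partial_\vartheta y\rangle$, with $\partial_\vartheta$ now taken at fixed $r$. By (4.1), $I'=-\xi I$. As $r\to0$, the function $I$ is bounded and $e^\mu\to0$, so $I\equiv0$. Together with $\xi'=-|y'|^2$, this gives
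$$y'=-\nabla\Xi,\qquad\Xi^2-|\nabla\Xi|^2=W.$$
Differentiating, we find that $S=\nabla^2\Xi(y(r))$ satisfies
$$y''=-Sy',\qquad S'+\xi S-S^2=\tfrac12\nabla^2W-y'\otimes y'.$$
Hence (4.7) equals
$$\big(h_0'+\xi h_0-\langle y',H\rangle\big)^2+\big|H'-h_0y'+SH\big|^2-e^{-\mu}(e^\mu B)',\tag{4.8}$$
where $B=\xi h_0^2-2h_0\langle y',H\rangle+\langle SH,H\rangle$.

Near $r=0$ the pair $(a,b)$ is a smooth function of $(r,\vartheta)$ with smooth inverse. The function $a\Xi$ is smooth, even in $a$, and equal to $k$ at $a=0$. So $S=\operatorname{diag}(1/r,0)+O(r)$ and $B=(h_0-h_1)^2/r+O(r)$. Smoothness of $h$ gives $h_0(0)=h_1(0)$. Thus the last term of (4.8) integrates to zero.

*Step 3: the equality case on $\mathfrak A$.* Suppose that both squares vanish. The vectors $y'$ and $J=\partial_\vartheta y$ form a basis of solutions of $V'=-SV$. So the second square gives $H=Xy'+c_1J$, with $c_1$ constant and $h_0=X'$.

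Put $Y=(h_1-h_2)/q'=X-c_1\dot r$. Then $h_2-\beta'Y=c_1\dot\beta$ and $h_0-Y'=-c_1(\log Q')^{\cdot}$. Subtracting gives
$$\tfrac12c_1\,\dot A_1/A_1=h_0-h_2-Y'+\beta'Y.$$
By (4.2) and Lemma 4.2, for large $r$ we get
$$|h|+|h'|\ge c|c_1|\,q'e^{-f}\ge c|c_1|\,r^{-5}.$$
Finite energy forces $c_1=0$.

The first square now gives $(e^\mu XX')'=e^\mu|h|^2$. Also $|XX'|\le|h|^2/|y'|\le Cr|h|^2$. Since $\|h\|<\infty$, the boundary term $e^\mu XX'$ tends to zero along suitable sequences $r\to0$ and $r\to\infty$. So $h=0$. ∎

**Corollary 4.4.** *An invariant ancient solution of $\partial_th=\mathcal Lh$ on $\mathfrak A$ or $\mathfrak B$ with $|h|\le Ce^{-3\psi^2/16}$ vanishes.*

*Proof.* We have $\mu=(\frac14+o(1))\psi^2$, so $\|h\|$ is bounded uniformly in time. Interior estimates justify the identity $\frac d{dt}\|h\|^2=-2\mathcal Q(h)\le-2c\|h\|^2$. Integrating from $-\infty$ gives $h=0$. ∎

## 5. Proof of Theorem 1.4

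### 5.1. Exchanging the caps

**Lemma 5.1.** *Let $g$ be an oval of one type. There is a family $\tilde g(t)$, $t\ll0$, of symmetric metrics on the space of the other type with these properties.*

1. *It satisfies (O1) for the other soliton with the same $\lambda$. It also satisfies (O2) and Lemma 3.1.*
2. *$\varrho^2\mathcal E=o(\Phi)$.*
3. *Whenever $\Lambda'(t)\to\infty$, we have $\tilde g-g=o(\Phi)$ on $\{b\ge\Lambda'\lambda\}$.*

*Proof.* Let $(g_1,f_1)$ be the soliton of $g$ and $(g_2,f_2)$ the other one. Near each tip use the coordinate $\rho=b/\lambda$. In the coordinates $(\rho,t)$, the time vector field of $g$ has the form $\partial_t+\lambda^{-2}V$. By (O1) and (1.1), the quantities
$$\lambda^{-2}g-g_1,\qquad V-\nabla f_1,\qquad\lambda^2\partial_t(\lambda^{-2}g),\qquad(\lambda^2)'$$
tend to zero locally smoothly. Choose $\Lambda(t)\to\infty$ so slowly that they are $o(e^{-\Lambda^2})$ in every $C^j$ norm out to $\rho=2\Lambda$. Require also $|t\Lambda'|\le1$, where here the prime is a time derivative, and $\Lambda^2=o(|\tau|)$.

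Let $\chi$ be a function of $\rho/\Lambda$ which is $0$ for $\rho\le\Lambda$ and $1$ for $\rho\ge2\Lambda$. Glue the cap $\{\rho\le2\Lambda\}$ of the second soliton to the outer part of the oval, identifying the coordinates $\rho$. Set
$$\tilde g=\chi g+(1-\chi)\lambda^2g_2,$$
and use the time vector field $\partial_t+\lambda^{-2}\big(\chi V+(1-\chi)\nabla f_2\big)$. Its flow identifies all time slices with one fixed space.

For $\rho\le\Lambda$, the soliton equation gives $\mathcal E=(\lambda^2)'g_2$. For $\rho\ge2\Lambda$ we have $\mathcal E=0$. In between, Lemma 4.1 shows that the rescaled data differ from those of the first soliton by $O(e^{-\rho^2/5})+o(e^{-\Lambda^2})$.

On $\{\rho\le2\Lambda\}$ we have $\Phi\ge ce^{-(3/16+o(1))\rho^2}$, and $\frac3{16}<\frac15$. This gives (2) and (3).

Properties (O1) and (O2) are clear. In the modified region $\zeta=(4+o(1))|\tau|$. Where also $\psi^2\ge L\lambda^2$, the quantities $\psi^2Z/\lambda^2$ and $-(\partial_t-\Delta)\psi^2$ are as close to $4$ as we like for large $L$. So the proof of Lemma 3.1 applies to $\tilde g$. ∎

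### 5.2. The estimate for the difference

Let $\tilde g$ be an oval, or a family given by Lemma 5.1. Set
$$[T]_t=\max_{j\le10}\ \sup\ \varrho^j|\nabla^jT|/\Phi.$$
The next proof combines a weighted blow-up argument, as in [BK], with a shooting argument, as in [AIK].

**Proposition 5.2.** *There is $\varepsilon>0$ such that the following holds for every sufficiently negative $t_*$. Let $\delta$ be a smooth function on $(-\infty,t_*]$ with*
$$0<\delta\le\varepsilon,\qquad0\le\delta_\tau\le\delta/8,\qquad[\varrho^2\mathcal E]_t\le\varepsilon\delta.$$
*Let $t_0<t_*$ and $c_0=2\delta(t_0)|t_0|^{1/4}$. Let $G_c$, $|c|\le c_0$, be a continuous family of smooth symmetric metrics with*
$$\big[G_c-\tilde g(t_0)+2c\operatorname{Ric}(\tilde g(t_0))\big]_{t_0}\le\varepsilon\,\delta(t_0).$$
*Then for some $c$, the solution of (2.3) with $\tilde g(t_0)+h(t_0)=G_c$ exists on $[t_0,t_*]$ and satisfies $|h|\le\delta\Phi$.*

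*Proof.* By Lemma 3.1(a),
$$\varrho^j|\nabla^j(c\operatorname{Ric})|\le C\zeta e^{-3\zeta/16}\,\delta\Phi\quad\text{at time }t_0.\tag{5.1}$$
So $[h]_{t_0}\le C\delta$. As long as $|h|\le C\delta\Phi$, local parabolic estimates at scale $\varrho$ give
$$\varrho^j|\nabla^jh|\le C\delta\Phi,\qquad j\le4,\tag{5.2}$$
and the solution continues.

Let $T(c)$ be the first time at which $F=|h|/(\delta\Phi)$ has maximum at least $1$. Suppose that $T(c)<t_*$ for every $c$; otherwise we are done.

*Claim.* At time $T(c)$, we have $\operatorname{tr}h\ne0$ on the equator, and $\partial_tF>0$ at a maximum point of $F$.

The claim implies that $T$ is continuous, and that the sign of $\operatorname{tr}h$ on the equator at time $T(c)$ is locally constant in $c$. For $c=\pm c_0$, Lemma 3.1(c) shows that $F$ is close to $2\sqrt3e^{-3/8}>1$ on the equator at time $t_0$. So $T(\pm c_0)=t_0$, and the two signs are opposite. This is a contradiction.

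To prove the claim, take a sequence of counterexamples with $\varepsilon_j\to0$ and exit times $t_j\to-\infty$. Let $x_j$ be a maximum point of $F$ at time $t_j$. Fix a large $L$. After passing to a subsequence, one of three cases occurs.

*Case 1: $\zeta\ge L$ and $\psi^2\ge L\lambda^2$ at $x_j$.* By (5.1), $t_j$ is not the initial time. So $|h|$ touches $\delta\Phi$ from below at $(x_j,t_j)$. There (2.3), (5.2) and Lemma 3.1(b) give
$$(\partial_t-\Delta)|h|\le C\Big(\frac1L+\varepsilon_j\Big)\frac{\delta\Phi}{\varrho^2}<\frac{\delta\Phi}{40\varrho^2}\le(\partial_t-\Delta)(\delta\Phi).$$
This is impossible.

*Case 2: $\psi^2\le L\lambda^2$ at $x_j$.* Rescale by $\lambda(t_j)^{-2}$ and divide $h$ by $\delta(t_j)$. Work in the frame in which the limiting soliton is stationary. In this frame the linearization of (2.3) is $\partial_th=\mathcal Lh$.

By (5.2) we obtain a nonzero limit solution with $|h|\le Ce^{-3\psi^2/16}$. If the initial times stay at bounded rescaled distance, the limit has zero initial data by (5.1), and we extend it by zero. In either event this contradicts Corollary 4.4.

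*Case 3: $\zeta\le L$ at $x_j$.* Rescale by $|t_j|^{-1}$ and divide $h$ by $\delta(t_j)|t_j|^{-3/4}$. By Lemma 3.1(c), the limit is a nonzero solution as in Lemma 3.2. It is therefore a nonzero multiple of $\operatorname{Ric}$, whose norm is proportional to $e^\tau$.

So $\operatorname{tr}h\neq0$ on the equator for large $j$. Since $x_j$ maximizes $F$, we have $\sigma(x_j)\to0$. At $(x_j,t_j)$,
$$\partial_\tau\log F\ge1-\tfrac34-\tfrac18-o(1)>0.$$
So these were not counterexamples, and the claim is proved. ∎

**Corollary 5.3.** *Let $g$ be an oval and $\tilde g$ as in Lemma 5.1. There are an oval $g'$ of the other type and diffeomorphisms $\phi_t$ such that $\phi_t^*g'(t)-\tilde g(t)=o(\Phi)$.*

*Proof.* Since $[\varrho^2\mathcal E]_t\to0$, we can choose $t_*$ and $\delta$ as in Proposition 5.2 with $\delta\to0$ as $t\to-\infty$. Take $G_c=\tilde g(t_0)-2c\operatorname{Ric}(\tilde g(t_0))$ and let $t_0\to-\infty$. A subsequence converges to an ancient solution of (2.3) with $|h|\le\delta\Phi$. Interior estimates give $h=o(\Phi)$.

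Undoing the DeTurck gauge gives a symmetric ancient Ricci flow $g'$. We have $\lambda\le C\varrho$ and $(\psi/\varrho)^2=u^2\zeta\le C(1+|\log\Phi|)$. Hence $(\psi+\lambda)^j|\nabla^jh|\to0$ uniformly for every $j$, and $g'$ inherits (O1) and (O2) from $\tilde g$. ∎

### 5.3. Conclusion of the proof

**Lemma 5.4.** *Every oval of type $\mathfrak B$ is the quotient of Perelman's oval, up to diffeomorphism, time translation and parabolic rescaling.*

*Proof.* By (O1) and (O2), $\sup|q|\to0$ as $t\to-\infty$, and $q$ vanishes at the tips. By (2.1), $\sup|q|$ is nonincreasing. So $q\equiv0$, and the lift to $S^4$ is rotationally symmetric.

Its sectional curvatures are $-p/\psi^2$ and $(1-Z)/\psi^2$. For $t\ll0$ they are positive on $\mathcal N$, because $m<0$ and $Z$ is small there. They are positive elsewhere by (O1). A conformally flat four-manifold with positive sectional curvature has positive curvature operator and isotropic curvature $R/3$. So the lift is uniformly PIC and weakly PIC2. It is also noncollapsed with bounded curvature, and Theorem 1.1 applies. ∎

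*Proof of Theorem 1.4.* Existence follows from Corollary 5.3 applied to the quotient of Perelman's oval.

Let $g_1,g_2$ be ovals of type $\mathfrak A$, and let $\tilde g_1,\tilde g_2$ be given by Lemma 5.1. Parabolic rescaling and time translation change $\Phi$ and $\varrho$ only by bounded factors. By Corollary 5.3 and Lemma 5.4, we may therefore normalize $g_1$ and $g_2$ so that both $\tilde g_i$ are $o(\Phi)$-close to the same Perelman oval. The weights of metrics that are $o(\Phi)$-close are comparable. So there are diffeomorphisms $\kappa_t$ with
$$\kappa_t^*\tilde g_2(t)-\tilde g_1(t)=o(\Phi).$$

Near the tips both rescaled metrics $\tilde g_i$ converge to $\mathfrak B$, and $\lambda_1/\lambda_2\to1$. Hence $\kappa_t$ converges locally smoothly to the identity in the coordinate $\rho$. By (O1), the caps of $g_1$ and $g_2$ are also identified with $\mathfrak A$ up to errors that tend to zero.

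Choose $\Lambda'(t)\to\infty$ so slowly that all these errors are $o(e^{-\Lambda'^2})$ out to $\rho=2\Lambda'$. Use the identification through $\mathfrak A$ for $\rho\le\Lambda'$, use $\kappa_t$ for $\rho\ge2\Lambda'$, and interpolate in between. By Lemma 5.1(3), this gives diffeomorphisms $\hat\kappa_t$ of $M_k$ with
$$\hat\kappa_t^*g_2(t)-g_1(t)=o(\Phi).\tag{5.3}$$

Now apply Proposition 5.2 with background $g_1$, so that $\mathcal E=0$. Fix $t_*$, take any constant $\delta\le\varepsilon$, and set
$$G_c=\hat\kappa_{t_0}^*\,g_2(t_0+c).$$
Since $c_0/\lambda(t_0)^2\to0$, Taylor's formula, (5.1) and (5.3) give the required bound on $G_c$ for $t_0\ll0$. The resulting solution is $g_2(\cdot+c)$ up to diffeomorphisms, by uniqueness for the Ricci flow.

Letting $\delta=\delta_j\to0$, we obtain numbers $c_j$ such that $g_2(t+c_j)$ converges to $g_1(t)$, up to diffeomorphisms, for each $t\le t_*$. The $c_j$ are bounded below, because the equatorial radius of $g_2$ tends to infinity as $t\to-\infty$. They are bounded above, because $g_2$ has positive scalar curvature and so a finite maximal time. Pass to a limit $c$.

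For all $t<t_*$, the metrics $g_1(t)$ and $g_2(t+c)$ then have the same profiles $a,b$ as functions of arclength. By forward uniqueness, the isometry that matches arclength does not depend on $t$, and the two flows coincide. ∎

## Appendix A. A priori bounds for ovals

We prove Theorem 1.5 and Proposition 2.1, working on the half $s\ge0$. The argument is based on the quantity $(\psi^2)_{ss}$, whose maximum principle appears in [DS] for the three-dimensional flow.

### A.1. The concavity of $\psi^2$

Let $\mathcal D=\partial_t-\partial_s^2+\psi^{-1}\psi_s\partial_s$ and $E_2=E+\psi^4q_{ss}^2$. By (O1) and (O2), the quantities $Z$, $|p|$ and $E_2$ are as small as we like on $\mathcal N$, if $\Lambda_0$ is large and $t\ll0$.

The variable $q$ enters the equations for $\psi$ and $ds$ in (2.1) only quadratically. Differentiating (2.1) therefore gives, on $\mathcal N$,
$$\begin{aligned}
\psi^2\mathcal Dm&=-4p^2+O(E_2),\\
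\psi^2\mathcal DZ&=-2p^2+4Zp+4Z(1-Z)+O(E),\\
\psi^2\mathcal DE&\le-E_2.
\end{aligned}\tag{A.1}$$
For the last line, put $q_1=\psi q_s$. Then $\psi^2\mathcal Dq=-8q$ and $\psi^2\mathcal Dq_1=-10q_1$, up to small multiples of $E_2^{1/2}$. The gradient terms in $\mathcal D(q^2+q_1^2)$ supply $-2q_1^2-2\psi^4q_{ss}^2$, up to a small multiple of $E_2$.

Choose a large constant $K$, then enlarge $\Lambda_0$, and set
$$m^+=m+KE,\qquad m^-=m+Z^2-KE.$$
We have $\psi^2\mathcal D(Z^2)\ge7Z^2-p^2-CE$. Also $5p^2\le6Z^2+C(m^-)^2+CK^2E^2$. So (A.1) gives
$$\mathcal Dm^+\le0,\qquad\psi^2\mathcal Dm^-\ge-C(m^-)^2.\tag{A.2}$$

By Lemma 4.1, $m^+<0<m^-$ on the soliton at distances at least $\Lambda_0$ from its tip. So these signs hold on $\partial\mathcal N$ for $t\ll0$. Together with (O2), this also shows that the suprema over $\mathcal N$ of the positive parts of $m^+$ and $-m^-$ tend to zero as $t\to-\infty$. In each use of the maximum principle below, this vanishing replaces an initial condition.

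The first inequality in (A.2) now gives $m^+\le0$. Hence $Y=-\psi\psi_s$ vanishes at $s=0$ and satisfies $Y_s=|m|$, and
$$|m|+KE=Z^2-m^-.\tag{A.3}$$
By (O1) the equator is at distance much larger than $\lambda$ from the tips. So (2.2) and (O2) give $X(t):=\psi(0,t)^2=(4+o(1))|t|$.

Let $z=s/\psi$. From (2.1) we get $\mathcal Ds\ge4\psi_s/\psi$ and $\psi^2\mathcal D\log\psi=4Z-2w$. For $z\ge1$ it follows that
$$\psi^2\mathcal D\log z\ge2w-4Z-4\sqrt Z+z^{-2}.$$
Since $(\psi\,\partial_s\log z)^2\le2z^{-2}+2Z$, we obtain
$$\psi^2\mathcal D\,z^{1/8}\ge\tfrac18z^{1/8}\qquad\text{on }\mathcal N\cap\{z\ge1\}.\tag{A.4}$$

Let $\bar\nu(\tau)$ be the supremum of $(-m^-)_+$ over $\{z\le1\}$ and all times up to $\tau$. Then $\bar\nu\to0$. By (A.2) and (A.4), the maximum principle for $-m^-/z^{1/8}$ gives
$$-m^-\le\bar\nu\,\max(1,z)^{1/8}\qquad\text{on }\mathcal N.\tag{A.5}$$
We have $\bar\nu>0$. Otherwise $Y_s\le Y^4/\psi^4$, which forces $Y\equiv0$ on $\mathcal N$ and contradicts (O1).

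### A.2. The central region

Fix a time and let $\bar\nu$ be the value at that time. Integrate $Y_s=|m|$ using (A.3) and (A.5). At this time and all earlier ones, for $\sigma\le\bar\nu^{-1/4}$, we get
$$u^2=4+o(1),\qquad|m|+E\le C\bar\nu(1+\sigma)^{1/8},\qquad Z\le C\bar\nu^2(1+\sigma)^3.$$

In the variables $(\sigma,\tau)$,
$$|t|\mathcal D=\partial_\tau-\partial_\sigma^2+\Big(\frac\sigma2+B\Big)\partial_\sigma,\qquad B=\frac{\psi_s}u+\int_0^\sigma\frac{3p+\frac23q_1^2}{u^2}\,d\sigma'.$$
Here $B=o(\sigma)$ wherever $u^2\ge2$, and $|B|\le C\bar\nu(1+\sigma)^2$ for $\sigma\le\bar\nu^{-1/4}$.

For a large constant $C_1$, the function $\bar\nu^4(C_1+\sigma^2)^8$ is a supersolution of $\psi^2\mathcal D+1$ on $\{\sigma\le\bar\nu^{-1/4}\}$. It exceeds $E$ on the boundary of this set, so by (A.1) it bounds $E$. Interior estimates for $q$ and $m$ then give, for $\sigma\le\frac12\bar\nu^{-1/4}$ and some $N$,
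$$E_2\le C\bar\nu^4(1+\sigma)^N,\qquad|m_\sigma|\le C\bar\nu(1+\sigma)^N.$$

Along any sequence $\tau_j\to-\infty$, the functions $m(\cdot,\tau_j+\cdot)/\bar\nu(\tau_j)$ therefore subconverge to an ancient solution of
$$m_\tau=m_{\sigma\sigma}-\tfrac\sigma2m_\sigma,\qquad|m|\le C(1+|\sigma|)^{1/8}.$$
Expansion in Hermite polynomials shows that this solution is constant.

Let $\gamma$ be the probability measure proportional to $e^{-\sigma^2/4}d\sigma$. Let $\chi$ be a cutoff which is $0$ on $[0,2]$ and $1$ on $[3,\infty)$, and put
$$\nu(\tau)=-\int\chi(u^2)\,m\,d\gamma.$$
We have shown that $m=-\nu+o(\bar\nu)$ and $m_\sigma=o(\bar\nu)$, locally uniformly in $\sigma$. In particular $\bar\nu=(1+o(1))\sup_{\tau'\le\tau}\nu(\tau')$.

Differentiate $\nu$ using (A.1). The set $|\sigma|\ge\frac12\bar\nu^{-1/4}$ contains all cutoff terms. The integrands there grow polynomially in $\sigma$, so this set contributes $o(\bar\nu^2)$. By dominated convergence,
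$$\nu_\tau=\int\chi\Big(\frac{4p^2}{u^2}+Bm_\sigma\Big)d\gamma+o(\bar\nu^2)=\nu^2+o(\bar\nu^2).$$

Whenever $\nu$ equals its running supremum, this gives $\nu_\tau>0$. Such times accumulate at $-\infty$, because $\nu\to0$ and $\bar\nu>0$. So $\nu$ is increasing and $\nu_\tau=(1+o(1))\nu^2$. Hence
$$\nu=\frac{1+o(1)}{|\tau|}.$$
This proves the last assertion of Proposition 2.1. By (2.2), $X'=-4-(2+o(1))/|\tau|$, so
$$\frac X{|t|}=4+\frac{2+o(1)}{|\tau|}.\tag{A.6}$$
Integrating $(\psi^2)_{ss}=2m$ gives Theorem 1.5(1).

### A.3. Estimates on the whole neck

Fix a small $\epsilon>0$, and on $\mathcal N\cap\{z\ge1\}$ put
$$w_\pm=\frac{1\pm\epsilon}{|\tau|}\pm|\tau|^{-3/2}z^{1/8}.$$
By (A.4), $\mathcal Dw_-<0$ for $\tau\ll0$. By Section A.2 and (O1), $-m^+\ge w_-$ on the boundary. So $-m^+\ge w_-$ throughout.

As long as $z\le\tau^2$, this gives $|m|\ge1/(2|\tau|)$, and hence $\psi\ge Y\ge s/(2|\tau|)$. By continuity, $z\le2|\tau|$ on all of $\mathcal N$.

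Now (A.5) gives $(m^-)^2\le Cz^{1/4}/\tau^2$, which is much smaller than $|\tau|^{-3/2}z^{1/8}$. By (A.2) and (A.4), $\mathcal D(-m^--w_+)<0$, and so $-m^-\le w_+$. Since $\epsilon$ is arbitrary, on $\mathcal N$ we have
$$\frac{1-o(1)}{|\tau|}\le|m|\le|m|+KE\le\frac{1+o(1)}{|\tau|}+Z^2.\tag{A.7}$$

Regard $Y^2=\psi^2Z$ as a function of $x=\psi^2$. It is decreasing, with $dY^2/dx=m$. Therefore
$$\int_x^XZ^2\,dx'\le\frac{Y(x)^4}x=Y(x)^2Z(x).$$
Integrating (A.7) gives
$$(1-o(1))\frac{X-\psi^2}{|\tau|}\le\psi^2Z\le\frac{1+o(1)}{1-Z}\cdot\frac{X-\psi^2}{|\tau|}.\tag{A.8}$$
By (A.6), $|\tau|(X-\psi^2)/|t|=\zeta-2+o(1)$. Thus (A.7) and (A.8) complete the proof of Proposition 2.1.

Finally, evaluate (A.8) at $\psi=\Lambda\lambda$, use Lemma 4.1, and let $\Lambda\to\infty$. This gives $4\lambda^2=(4+o(1))|t|/|\tau|$. Integrating $(\psi^2)_s=-2Y$ with (A.8) gives Theorem 1.5(2) and the diameter. ∎
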